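# Rank rigidity for CAT(0) spaces without 4-flats

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group act geometrically on a proper CAT(0) space $X$ without 4-flats. We prove that it satisfies the duality condition, and hence the Closing Lemma. If $X$ is geodesically complete, then $X$ contains a periodic rank one geodesic, or it is a symmetric space, a Euclidean building or a product. The same holds for non-discrete cocompact groups without a fixed point at infinity.

## 1. Introduction

A geodesic line has *rank one* if it bounds no flat half-plane. Ballmann and Buyalo [BBu] made two conjectures about a proper CAT(0) space with a sufficiently large discrete isometry group.

* *Closing Lemma.* If there is a rank one geodesic, then there is a periodic one.
* *Diameter Rigidity.* If there is none and the space is geodesically complete, then it is a symmetric space, a Euclidean building or a product.

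Ballmann [Ba, Question III.1.6] also asked whether geometric actions satisfy the *duality condition*. This condition says that for every line $\ell$ there are group elements $g_i$ with $g_i^{\pm1}o\to\ell(\pm\infty)$, where $o$ is a base point.

**Previous results.** For geometric actions, both conjectures are known for manifolds [Ba], piecewise smooth 2-complexes [BB1] and cube complexes [CS]. Diameter Rigidity is known for piecewise Euclidean 3-complexes [BB2]. For general CAT(0) spaces, the best unconditional result I know is due to Stadler [S1]. Building on Ricks [Ri], he treats both conjectures for geometric actions on spaces **without 3-flats**.

When larger flats are present, the known rigidity theorems need further hypotheses. The theorems in [S2] assume that every geodesic lies in an $n$-flat and that a suitable periodic $n$-flat exists. In [S3], assuming the duality condition, Stadler shows that the space is rigid or its geodesic flow has a dense orbit. To obtain a rank one geodesic he also assumes a regular point in the Tits boundary. The weaker dichotomy between a rank one element and linear divergence is known in general [KR]; see also [DSZ].

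**Main Theorem.** *Let $X$ be an unbounded proper CAT(0) space **without 4-flats**. Let $G$ act cocompactly by isometries. Assume that the action is properly discontinuous, or that it has no fixed point at infinity.*

1. *Every point of $\partial_\infty X$ lies in a minimal closed invariant set, and $G$ satisfies the duality condition.*
2. *If $X$ contains a rank one geodesic, then it contains a $G$-periodic one.*
3. *The Tits boundary is a spherical building or a join, or else $G$ acts minimally and proximally on $\partial_\infty X$.*
4. *If $X$ is geodesically complete and has no rank one geodesic, then it is a Riemannian symmetric space, a Euclidean building or a non-trivial product.*

Parts 2 and 4 extend Theorems A and B of [S1] from spaces without 3-flats to spaces without 4-flats, and to non-discrete groups. In particular, rank rigidity holds for geometric actions on all geodesically complete CAT(0) spaces of dimension at most three. The results of [S1, S2, S3] are not used. We do not settle the conjectures for spaces containing 4-flats or for non-cocompact actions.

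**Outline.** Following Guralnik and Swenson [GS], we retract the boundary onto a convex spherical set $C$. Section 3 proves rigidity when $C$ has full dimension. Section 4 gives a criterion for full dimension. Both sections are valid in every dimension. Section 5 proves parts 1–3, and Section 6 excludes minimal proximal actions in part 4.

## 2. Preliminaries

Throughout, $X$ is an unbounded proper CAT(0) space and $G$ acts cocompactly. To *recentre* a sequence of pointed configurations means to apply elements of $G$ and pass to a subsequence so that it converges.

Write $\partial$ for the boundary and $\angle$ for the angular metric, and put $\langle\xi,\eta\rangle=\cos\angle(\xi,\eta)$. The metric $\angle$ is CAT(1) and lower semicontinuous in the cone topology. Topological terms for $\partial$ refer to the cone topology, and metric terms to $\angle$. *Antipodes* are points at distance $\pi$. A Busemann function $b_\xi$ has asymptotic slope $-\langle\xi,\eta\rangle$ along rays to $\eta$. We write $P(\cdot)$ for parallel sets. See [BH] for background.

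Let $N$ be the geometric dimension of $(\partial,\angle)$. We use the following facts.

* **(F1)** [Kl] The maximal dimension of a flat is $N+1$. Metrically compact subsets of $\partial$ have topological dimension at most $N$.
* **(F2)** [BL] Let $S\subset\partial$ be a round $N$-sphere, $z\in S$ and $\eta\in\partial$. Then $\eta$ has an antipode $e\in S$ with $\angle(\eta,z)+\angle(z,e)=\pi$. Thus $-\langle\eta,z\rangle=\max_e\langle z,e\rangle$, the maximum being over the antipodes of $\eta$ in $S$.
* **(F3)** [Ly, Lemma 4.1] For antipodes $m,n$, the set
$$\Sigma(m,n)=\{\eta:\angle(m,\eta)+\angle(\eta,n)=\pi\}$$
is a spherical suspension with poles $m,n$. If a line $\ell$ joins them, this set is $\partial P(\ell)$.
* **(F4)** [Le, §2] Every round $N$-sphere bounds a flat. For $n\in\partial$, the completed space $X_n$ of strong asymptote classes of rays to $n$ is CAT(0). The natural map $X\to X_n$ is 1-Lipschitz. It is isometric on the cross section of $P(\ell)$ for every line $\ell$ ending at $n$.

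Projection onto a closed convex set $Y$ does not increase $b_\xi$ for $\xi\in\partial Y$. It maps a flat whose boundary lies in $\partial Y$ to a parallel flat. By cocompactness and (F1), there is a constant $\kappa$ such that parallel $(N+1)$-flats are at distance at most $\kappa$.

### Duality

Let $E$ be the closure of $G$ in $\partial^\partial$. It is a compact semigroup of 1-Lipschitz maps, and $E\xi$ is the orbit closure of $\xi$.

Points $p,q$ are *dual* if $g_io\to p$ and $g_i^{-1}o\to q$ for some $g_i\in G$. This relation is symmetric, closed and $G\times G$-invariant. The set $D(q)$ of points dual to $q$ is non-empty. If in addition $g_i\eta\to\eta'$, then
$$\angle(p,\eta')\le\pi-\angle(q,\eta).\tag{2.1}$$
This is the $\pi$-convergence of [PS], and it does not need discreteness. Indeed,
$$[b_\eta(g_i^{-1}o)-b_\eta(o)]+[b_{g_i\eta}(g_io)-b_{g_i\eta}(o)]=0.$$
Divide by $d(o,g_io)$ and use convexity to get $\langle q,\eta\rangle+\langle p,\eta'\rangle\ge0$.

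For a non-empty closed invariant set $A$, put $\varrho_A(\xi)=\sup_{a\in A}\angle(\xi,a)$. Both $\varrho_A$ and $\angle(\cdot,A)$ are invariant and lower semicontinuous. Hence they are constant on minimal sets. Let $Z$ be the union of all minimal sets.

**Lemma 2.1.**

(a) *If $\xi,\eta$ are antipodes, then $D(\xi)\subset E\eta$.*

(b) *Let $n$ be antipodal to a point $m$ of a minimal set $M$. Then $D(n)=M$. If $A$ is closed and invariant, every point of $A$ nearest to $n$ lies in $\Sigma(m,n)$, at distance $\varrho_A(m)$ from $m$.*

(c) *If every minimal set contains a point with an antipode in $Z$, then $Z=\partial$. If $Z=\partial$, then any two antipodes are dual.*

*Proof.* Part (a) follows from (2.1), and it gives $D(n)=M$ in (b). Applying (2.1) with $(p,q)=(n,m)$ yields $\angle(n,A)\le\pi-\varrho_A(m)$. The triangle inequality finishes (b).

For (c), any $\xi$ is dual to all points of some minimal set. One of these has an antipode $n\in Z$, so $\xi\in En\subset Z$ by (a). Finally, if $E\eta$ is minimal, the inclusion in (a) is an equality. ∎

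To *pull from $\xi$*, recentre along a ray to $\xi$ and take a cluster point $T\in E$ of the group elements used. The ray converges to a line from some $p\in D(\xi)$ to $T\xi$. By (2.1) and the Lipschitz property,
$$\angle(T\xi,T\eta)=\angle(\xi,\eta),\qquad T\eta\in\Sigma(T\xi,p)\qquad(\eta\in\partial).\tag{2.2}$$

Fix a minimal non-empty closed set $\Omega$ of parametrized flats $F:\mathbb R^{N+1}\to X$ that is invariant under $G$ and under translations of the domain. Write $F[v]$ for the ideal point of $F$ in direction $v$. We call the spheres $\partial F$, $F\in\Omega$, *good*.

**Lemma 2.2.** *Let $S$ be good and $z\in S$.*

(a) *The points $z$ and $-z$ are dual.*

(b) *If $A$ is closed and invariant, then $\angle(z,A)=\angle(z,A\cap S)$ and $\varrho_A(z)=\pi-\angle(-z,A\cap S)$.*

(c) *Some $T\in E$ maps $\partial$ into a good sphere.*

*Proof.* (a) For fixed $v$, the set of $F\in\Omega$ for which $F[v]$ and $F[-v]$ are dual is closed and invariant. Pulling along a flat shows that it is non-empty. So it is all of $\Omega$.

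(b) For $a\in A$, take the antipode $e$ given by (F2). Then $-e\in D(e)\subset A$ and $\angle(z,-e)=\angle(z,a)$.

(c) This is the folding argument of [GS]. Pull along a flat of $\Omega$ successively in the directions of a basis $(v_i)$. We obtain $T\in E$ and $F\in\Omega$ with $T\partial\subset\Sigma(F[v_i],F[-v_i])$ for all $i$. By (F2), each $T\eta$ then has a single antipode $e\in\partial F$, and $T\eta=-e$. ∎

### Chambers

Fix an idempotent $u$ in a minimal left ideal of $E$, and put $C=u\partial$. Since $uEu$ is a group, it acts on $C$ as a group $G_0$ of isometries. In particular, every $T\in E$ is isometric on $C$.

As a 1-Lipschitz retract, $C$ is complete and $\pi$-convex. By Lemma 2.2(c), we may identify it with the unit vectors of a closed convex cone $\hat C$ spanning a Euclidean space $V$. Interiors are taken in the unit sphere $S(V)$. We have $\dim C=\dim V-1\le N$ and $G_0\subset O(V)$.

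A *chamber* is a map $c=T|_C$ with $T\in E$. The chambers form a compact minimal $G$-space under pointwise convergence, and they are stable under precomposition by $G_0$. We call the maps $\gamma u$, $\gamma\in G_0$, *retractions*. For every chamber $c$ there is a retraction $\tau$ with $\tau c=\mathrm{id}$. The minimal sets are exactly the sets
$$M_\theta=\{c(\theta):c\text{ a chamber}\},\qquad\theta\in C,$$
and $uM_\theta=G_0\theta$.

For a chamber $c$ and $\eta\in\partial$, there is a unique $\pi_c\eta\in V$ with
$$\langle c\zeta,\eta\rangle=\langle\zeta,\pi_c\eta\rangle\qquad(\zeta\in C).$$
To see this, pull from $\eta$. By (2.2), $\hat C$ embeds isometrically in the cone over a suspension. That cone splits off a line, and the left side is the coordinate along this line.

Consequently, for two chambers there is a linear map $B(c,c')$ with $\langle c\zeta,c'\zeta'\rangle=\langle\zeta,B(c,c')\zeta'\rangle$. Write $B\le B'$ if $\langle\zeta,B\zeta'\rangle\le\langle\zeta,B'\zeta'\rangle$ on $C\times C$. We often use the following observation.

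**(L)** A linear form that is non-negative on $C$ and vanishes at an interior point is zero. The same holds for bilinear forms on $C\times C$.

If $C=S(V)$, then $Z=\partial$ by Lemma 2.1(c), and $\partial=\Sigma(\theta,-\theta)$ by linearity. So parts 1 and 3 of the theorem hold in this case.

## 3. Chambers of full dimension

**Proposition 3.1.** *If $\dim C=N\ge1$ and $G$ fixes no point of $\partial$, then $Z=\partial$, and $\partial$ is a building or a join.*

We may assume $C\ne S(V)$. An *apartment* is an isometric embedding $\sigma:S(V)\to\partial$ whose restriction to $C$ is a chamber.

**Lemma 3.2.** *Let $c$ be a chamber, $\theta\in\operatorname{int}C$, and $n$ an antipode of $c\theta$. Then $\pi_c:\Sigma(c\theta,n)\to S(V)$ is an isometry, and its inverse is an apartment extending $c$. In particular, every round $N$-sphere through $c\theta$ is the image of an apartment extending $c$.*

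*Proof.* By (L), $\pi_cn=-\theta$, so $c(C)\subset\Sigma(c\theta,n)$. The meridians that start in $c(C)$ form a round $N$-sphere containing $c(C)$. Applying (F2) to this sphere and using (L), we find that $\pi_c\eta$ is a unit vector for every $\eta$. Hence every geodesic from $c\theta$ starts in $c(C)$, and there are no other meridians. ∎

Let $W$ be the set of $w\in O(V)$ such that $\sigma w$ is an apartment for every apartment $\sigma$. It is a closed subsemigroup of a compact group, hence a group. It contains $G_0$.

**Lemma 3.3.** *For all $\theta,\theta'\in C$ there is $w\in W$ with*
$$\angle(\theta,w\theta')=\sup\{\angle(m,m'):m\in M_\theta,\ m'\in M_{\theta'}\}.$$

*Proof.* By continuity, we may assume that $\theta,\theta'$ are interior and that the concave function
$$\zeta\mapsto\inf\{\langle\zeta,\pi_ck\rangle:c\text{ a chamber},\ k\in M_{\theta'}\}$$
is differentiable at $\theta$. Let $q$ be its gradient there. It is the only possible minimizing vector $\pi_ck$.

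Let $\sigma$ be an apartment. By Lemmas 2.1(b) and 3.2, the point of $M_{\theta'}$ nearest to $\sigma(-\theta)$ is $\sigma(q)$. By Lemma 3.2 there is $w_\sigma\in O(V)$ with $w_\sigma\theta'=q$ such that $\sigma w_\sigma$ is an apartment. Fix an apartment $\sigma_1$ and put $w=w_{\sigma_1}$. We show that $w\in W$.

Given $\sigma$, put $c=\sigma|_C$. Choose $g_j$ with $g_jc\to\sigma_1|_C$, and put $c_j=g_j^{-1}\sigma_1w|_C$. By semicontinuity, every limit of $B(c,c_j)$ is $\le w$. Since $w$ minimizes at $(\theta,\theta')$, (L) gives $B(c,c_j)\to w$.

Pull from $c\theta$. By (2.2), (L) and Lemma 3.2, the resulting map is $T=\sigma_\infty\pi_c$ for an apartment $\sigma_\infty$. So both $\sigma_\infty w|_C=\lim Tc_j$ and $\sigma_\infty w_\sigma|_C$ are chambers. Near $\theta'$ they differ by $w_\sigma^{-1}w$. Applying $u$ shows that $w_\sigma^{-1}w\in G_0$. Thus $\sigma w$ is an apartment. ∎

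A boundary point of $C$ is *smooth* if $\hat C$ has a unique outer unit normal there. The cone $\hat C$ is the intersection of its supporting half-spaces at smooth points.

**Lemma 3.4.** *Let $\xi$ be a smooth boundary point with outer normal $\nu$, and let $r$ be the reflection in $\nu^\perp$. If $\langle w\theta_0,\nu\rangle>0$ for some $w\in W$ and $\theta_0\in\operatorname{int}C$, then $r\in W$.*

*Proof.* Fix an apartment $\sigma$ and put $c=\sigma|_C$.

*Step 1. There are $\theta_*\in\operatorname{int}C$, $n\in\partial$ and a 1-Lipschitz map $f:S(V)\to C$ with $f|_C=\mathrm{id}$ such that*
$$-\langle n,\sigma q\rangle\ge\langle\theta_*,f(q)\rangle\qquad(q\in S(V)).\tag{3.1}$$

By Baire's theorem, choose $n\in D(\theta_0)$ at which the functions $\angle(\cdot,\sigma q)|_{D(\theta_0)}$ are continuous for a countable dense set of $q$. Take $g_j$ with $g_jo\to\theta_0$ and $g_j^{-1}o\to n$. Multiply on the left by elements approximating $u$ and take a diagonal subsequence. We may then also assume that $g_j\sigma$ converges to a map $f_0:S(V)\to C$ with $\gamma=f_0|_C\in G_0$.

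Let $n_0$ be an antipode of $\theta_0$. Then $n_0\in D(\theta_0)$, and $g_j^{-1}n_0\to n$ by (2.1). Hence
$$\angle(n,\sigma q)=\lim\angle(n_0,g_j\sigma q)\ge\pi-\angle(\theta_0,f_0q).$$
Put $f=\gamma^{-1}f_0$ and $\theta_*=\gamma^{-1}\theta_0$.

*Step 2. Some apartment extending $c$ branches from $\sigma$ at $\xi$.*

By (3.1), $n$ is antipodal to $c\theta_*$. Let $\sigma'$ be the apartment extending $c$ with $\sigma'(-\theta_*)=n$. Put $q_s=\xi\cos s+\nu\sin s$.

Any limit $a$ of $(f(q_s)-\xi)/s$ as $s\downarrow0$ satisfies $a\perp\xi$ and $\langle a,\nu\rangle\le0$. It also satisfies $|a-t|\le|\nu-t|$ for all $t\perp\xi,\nu$. So $a$ is a non-positive multiple of $\nu$, and (3.1) gives
$$-\langle n,\sigma q_s\rangle\ge\langle\theta_*,\xi\rangle-o(s).$$
On the other hand, $-\langle n,\sigma'q_s\rangle=\langle\theta_*,q_s\rangle$ has derivative $\langle\theta_*,\nu\rangle<0$ at $s=0$. Thus $d\sigma(\nu)\ne d\sigma'(\nu)$ in the tangent cone at $c\xi$.

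The two differentials agree on the half-space $\langle\cdot,\nu\rangle\le0$. Their images lie in the parallel set $\mathbb R^{N-1}\times Y$ of its boundary, where $Y$ is a cone of dimension at most one. Therefore $d\sigma(\nu)$ and $d\sigma'(\nu)$ make the angle $\pi$.

*Step 3. The map $\sigma r$ is an apartment.*

Put $c'=\sigma'w|_C$ and $n_\theta=\sigma(-rw\theta)$ for $\theta$ near $\theta_0$. By Step 2, the segments from $c\xi$ to $c'\theta$ and to $n_\theta$ make the angle $\pi$. Their lengths add up to $\pi$. So $n_\theta$ is antipodal to $c'\theta$, and $\pi_{c'}n_\theta=-\theta$.

It follows that $c\xi$ and all the points $n_\theta$ lie in $\Sigma(c'\theta_0,n_{\theta_0})$. Let $\sigma_2$ be the corresponding apartment extending $c'$. The apartment $\sigma_2w^{-1}$ agrees with $\sigma r$ at $\xi$ and near $-w\theta_0$. By uniqueness of geodesics, the two maps agree on an open subset of $C$. By Lemma 3.2 they are equal. ∎

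*Proof of Proposition 3.1.* Fix $\theta_0\in\operatorname{int}C$ and put $v=\int_Ww\theta_0\,dw$.

If $v\notin\hat C$, then $\langle v,\nu\rangle>0$ for the normal $\nu$ at some smooth point. Lemma 3.4 gives $r\in W$, although $rv\ne v$. This is impossible. If $v\in\hat C\setminus\{0\}$, Lemma 3.3 shows that $M_{v/|v|}$ is a single point, which is excluded. So $v=0$.

Since $\langle\theta_0,\nu\rangle<0$, Lemma 3.4 now applies at every smooth point. In any $W$-orbit in $S(V)$, a point nearest to $\theta_0$ must lie in $C$, for otherwise a reflection would bring it closer. Thus $WC=S(V)$, and all apartments lie in $Z$. Lemma 2.1(c) gives $Z=\partial$.

Every point now lies in a chamber, hence in a round $N$-sphere. So $\partial$ is geodesically complete by (F2). For any $m$, the set $Em\cup D(m)$ contains all antipodes of its points and consists of at most two minimal sets. It is proper, because $G_0$ has infinitely many orbits in $C$. By [Ly, Main Theorem], a finite-dimensional geodesically complete CAT(1) space with such a non-empty proper closed subset is a building or a join. ∎

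## 4. A criterion for full dimension

**Proposition 4.1.** *Let $N\ge1$, let $\theta\in\operatorname{int}C$, and let $S$ be good. If $M_\theta\cap S$ has an isolated point, then $\dim C=N$.*

Put $M=M_\theta$ and let $m_0$ be the isolated point. By Lemma 2.2(b), for some small $s>0$ the closed invariant set
$$A=\{\varrho_M\le\pi-s\}$$
contains the sphere of radius $s$ about $-m_0$ in $S$.

Let $e_0$ be the first basis vector of $\mathbb R\times\mathbb R^N$. For a flat $F:\mathbb R\times\mathbb R^N\to X$, put $m_F=F[e_0]$ and $n_F=F[-e_0]$. Call $F$ *admissible* if $m_F\in M$ and $A$ contains the sphere of radius $s$ about $n_F$ in $\partial F$. Admissible flats form a non-empty closed set, invariant under $G$ and translations.

Let $P_F=\mathbb R\times Y_F$ be the parallel set of $F(\mathbb Re_0)$, with $F(0)\in Y_F$. Put $L_F=F(0\times\mathbb R^N)$. By the triangle inequality,
$$\{a\in A:\angle(n_F,a)=s\}\subset\Sigma(m',n_F)\quad\text{for every antipode }m'\in M\text{ of }n_F.\tag{4.1}$$
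Taking $m'=m_F$, the meridians through these points define a compact set $K_F\subset\partial Y_F$ containing $\partial L_F$.

**Step 1. Measuring $K_F$.** Normalize Busemann functions on $Y_F$ to vanish at $F(0)$, and put $\beta=\max_{k\in\partial L_F}b_k$. By (F2), each point of $\partial Y_F$ has an antipode in $\partial L_F$. Therefore
$$\beta(y)/d(F(0),y)\to1\quad\text{as }y\to\infty.\tag{4.2}$$
For each $R$, the convex sets $\{\beta\le R\}$ are bounded uniformly in $F$. Otherwise a recentred limit would violate (4.2).

For integers $R\ge1$ and $k,k'\in K_F$, define
$$I_R(k,k')=\min_{\beta\le R}(b_k+b_{k'})-\min_{\beta\le R}b_k-\min_{\beta\le R}b_{k'}.$$
Projection shows that $I_R$ is unchanged if $Y_F$ is replaced by a closed convex subset whose boundary contains $\partial L_F$, $k$ and $k'$.

For closed $K\subset K_F$, let $p_R(K)$ be the largest cardinality of a subset whose distinct points satisfy $I_R\ge1$. We have $I_R(k,k')\le2\sup_{\beta\le R}|b_k-b_{k'}|$. So Arzelà–Ascoli gives a bound $p_R\le q_R$ independent of $F$. Put
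$$|K|=\sum_R2^{-R}p_R(K)/q_R.$$

This size is strictly monotone on closed sets. Indeed, let $k\notin K$, and suppose that $I_R(k,k_R)<1$ with $k_R\in K$ for arbitrarily large $R$. Then there are points $y_R$ with $\beta(y_R)\le R$ and $(b_k+b_{k_R})(y_R)\le1-2R$. By (4.2), both Busemann functions decrease along $[F(0),y_R]$ at average rate tending to one. Convexity forces $k_R\to k$, a contradiction. Thus $p_R(K\cup\{k\})>p_R(K)$ for large $R$.

Suppose that $F_j\to F$, $Y_{F_j}\to Y$ and $K_{F_j}\to K$. Then $Y\subset Y_F$ and $K\subset K_F\cap\partial Y$. The functions $I_R$ converge, so $\limsup|K_{F_j}|\le|K|$. Hence $|K_F|$ attains a maximum.

Let $\mathcal M$ be the set of maximizers. It is closed and invariant under $G$ and translations along $e_0$. Strict monotonicity gives
$$F_j\in\mathcal M,\quad F_j\to F\quad\Longrightarrow\quad K_{F_j}\to K_F.\tag{4.3}$$

**Step 2.** *There is $L$ such that, for all $m\in M$ and $y\in X$, some $F\in\mathcal M$ has $m_F=m$ and $d(F(0),y)\le L$.*

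Fix $F\in\mathcal M$ and put $n=n_F$. Let $m'\in M$ satisfy $\angle(m',n)>\pi-s$. By (F2), it has an antipode $e\in\partial F$ with $\angle(n,e)<s$. Admissibility gives $\varrho_M(e)\le\pi-\angle(n,e)$, so $e=n$.

By (4.1), (F3) and (F4), there is an admissible flat $F'$ with ends $m',n$ whose boundary shares the $s$-ball about $n$ with $\partial F$. Regard $Y_F$ and $Y_{F'}$ as convex subsets of $X_n$. There $K_F=K_{F'}$, and $L_F$ and $L_{F'}$ are parallel. Choose $F'(0)$ to be the projection of $F(0)$ to $L_{F'}$. Then the two functions $\beta$ agree on $X_n$. Both versions of $I_R$ can be computed in $X_n$, so they agree too. Hence $F'\in\mathcal M$.

The closed sets $\{m_F:F\in\mathcal M,\ d(F(0),o)\le j\}$, $j\in\mathbb N$, therefore cover an open subset of $M$. By Baire's theorem one of them has interior, and finitely many of its translates cover $M$. Cocompactness finishes the step.

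**Step 3.** *Put $\kappa_1=\kappa+1$. For every $R$ there is $t_R>0$ with the following property. If $F\in\mathcal M$, $F'$ is admissible, $m_{F'}=m_F$ and $d(F(0),F'(0))\le R$, then $d(F'(t_Re_0),P_F)\le\kappa_1$.*

Otherwise take counterexamples $F_j,F_j'$ at time $2j$ and recentre at time $j$. The limit flats $F,F'$ have parallel axes, so $\partial L_{F'}\subset K_F$. By (4.3), $\partial F'$ lies in the boundary of $\lim P_{F_j}$. Projection to this convex set gives a flat parallel to $F'$ at distance at least $\kappa_1$. This is impossible.

**Step 4.** *There is $\varepsilon>0$ with the following property. If $F\in\mathcal M$ and $F_1$ is admissible with $m_{F_1}=m_F=m$, then the $\varepsilon$-ball about $m$ in $\partial F_1$ lies in $\partial P_F$.*

Recentre along the axis of $F$ towards $m$. As in Step 3, the limit of $F_1$ has a parallel flat in the limit of $P_F$. The latter limit is an isometric copy of $P_F$. Transport the parallel flat back to $P_F$. By (4.3), this gives an admissible flat $F_2\subset P_F$ for which $g(v)=d(F_1v,F_2v)$ satisfies
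$$\lim_{t\to\infty}g(v+te_0)\le\kappa\quad\text{for all }v.$$

Put $t=t_{L+5\kappa_1+2}$, and suppose $g(v)\le5\kappa_1+2$. Use Step 2 to choose $F'\in\mathcal M$ with end $m$ and base point within $L$ of $F_1(v)$. By Step 3, both points $F_i(v+te_0)$ are within $\kappa_1$ of $P_{F'}$. Rays to $m$ in $P_{F'}$ keep a constant distance from each other. Hence
$$g(v+te_0)\le\kappa+4\kappa_1\le5\kappa_1.$$
Since $g$ is 2-Lipschitz, the non-empty set $\{g\le5\kappa_1\}$ is stable under adding $te_0+w$ whenever $|w|\le1$. This proves the claim with $\varepsilon=\arctan(1/t)$.

**Conclusion.** Fix an admissible $F_1$, put $m=m_{F_1}$, and take $\xi$ in the above ball. By Steps 2 and 4, every ball of radius $L$ in $X$ contains the apex of a flat sector spanned by $m$ and $\xi$. Thus every element of $E$ preserves $\angle(m,\xi)$.

Write $m=c\theta$ and choose a retraction $\tau$ with $\tau c=\mathrm{id}$. Then $\langle\tau\xi-\pi_c\xi,\cdot\rangle$ is non-negative on $C$ and vanishes at $\theta$. By (L), $\pi_c\xi=\tau\xi$, so $\xi=c(\tau\xi)$. Hence $c(C)$ contains an $N$-dimensional ball. ∎

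## 5. The duality condition

Assume now that $N\le2$ and that $G$ fixes no point of $\partial$. If $N=0$, every minimal set contains an antipodal pair, and parts 1 and 3 hold. By Sections 2 and 3, it remains to consider the case
$$\dim C<N,\qquad C\text{ a point or an arc}.$$
Then $G_0$ is finite. By Lemma 2.2(c), fix a good sphere $S$ containing a chamber $c_0$, with $uc_0=\mathrm{id}$. Proposition 4.1 says:
$$M_\theta\cap S\text{ has no isolated points if }\theta\in\operatorname{int}C.\tag{5.1}$$

### A generic relative position

Choose a minimal element $B$, for the order $\le$, in the closure of the set of all $B(c,c')$. Let $\mathcal H$ be the pointwise closure of the maps $\pi_c:\partial\to V$. It is compact, and its elements are uniformly Lipschitz. Order it by pairing values with elements of $C$.

For each retraction $\tau$ there is a minimal element $\varphi\in\mathcal H$ such that
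$$\langle\varphi x,\zeta\rangle\le\langle\tau x,B\zeta\rangle\quad(x\in\partial,\ \zeta\in C),\qquad\text{with equality for }x\in Z.\tag{5.2}$$
To obtain the inequality, approximate $B$ by $B(c,c')$, approximate $c\tau\in E$ by $g\in G$, and take a limit of the maps $\pi_{g^{-1}c'}$. Then pass to a minimal element below this limit. Equality holds on each chamber $c$ with $\tau c=\mathrm{id}$, by minimality of $B$. These chambers cover $Z$.

**Lemma 5.1.** *If $C$ is an arc, then $B$ is orthogonal.*

*Proof.* Identify $S$ with the unit sphere of $V\oplus\mathbb R\nu$, so that $c_0$ is the inclusion. Take $\tau=u$, $\zeta\in C$ and $m\in\operatorname{int}C$. By (F2), the function $h=-\langle\varphi(\cdot),\zeta\rangle$ on $S$ has the form $h(x)=\max_{e\in Q}\langle x,e\rangle$ with $Q\subset S$ compact. By (L), every maximizer $e$ at $m$ has $V$-component $-B\zeta$.

Let $x=x_V+y\nu\in S$ be near $m$. Since $u$ is 1-Lipschitz, $\langle ux,\cdot\rangle\ge\langle x_V,\cdot\rangle$ on $C$. Testing on both sides of $m$ gives two estimates:

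* if $x_V$ is a multiple of $m$, then $ux=m+O(y^2)$;
* if $ux=m$, then $x_V=m+O(y^2)$.

By the first estimate and (5.2), both derivatives of $h$ at $m$ in the directions $\pm\nu$ are non-negative. So if $|B\zeta|<1$, then $Q$ contains both vectors $-B\zeta\pm a\nu$, for some $a>0$.

By (5.1), there are points $x\ne m$ in $M_m\cap S$ arbitrarily near $m$. They satisfy $ux=m$ because $G_0$ is finite, so $h(x)=h(m)$. But the second estimate gives $y\ne0$ and $h(x)\ge h(m)+a|y|-O(y^2)$. This is a contradiction. Hence $|B\zeta|=1$ for all $\zeta\in C$. ∎

**Lemma 5.2.** *Let $0<\Delta<\pi$. Choose $\varepsilon,\varepsilon',\delta>0$ in this order, each sufficiently small in terms of the preceding numbers. There are no segments $J=[m_0,m_1]$ and $J'=[m_0',m_1']$ in $\partial$, of lengths $\varepsilon$ and $\varepsilon'$, satisfying the following up to error $\delta$:*

1. *$\angle(x,x')\ge\Delta$ on $J\times J'$, with equality at the four pairs of endpoints;*
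2. *$\angle(x,m_0')=\angle(x,m_1')\le\angle(x,z')$ for all $x\in J$, where $z'$ is the midpoint of $J'$.*

*Proof.* Map $(x,x',t)\in J\times J'\times[\frac12-\lambda,\frac12+\lambda]$ to the point dividing $[x,x']$ at fraction $t$. Fix $\lambda=\lambda(\Delta)>0$ so that the distances from the image to both segments stay in a compact subinterval of $(0,\pi/2)$. We show that opposite faces of this cube have disjoint images.

For the $t$-faces, compare distances from $m_0$.

Suppose $q\in[m_0,x']\cap[m_1,y']$. Condition 1 and the triangle inequality give
$$\angle(q,x)\ge\angle(q,m_i)-\varepsilon'-2\delta\qquad(x\in J,\ i=0,1).$$
So the endpoints of $J$ are almost equidistant from $q$, and its midpoint is almost as far from $q$ as they are. This contradicts CAT(1) comparison when $\varepsilon'$ and $\delta$ are small in terms of $\varepsilon$.

If $q\in[x,m_0']\cap[y,m_1']$, condition 2 gives the same contradiction for $J'$, with error $O(\delta)$.

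By (F1), the image of the cube has dimension at most two. So the three pairs of face images admit closed separators with empty intersection. Their preimages separate the opposite faces of a 3-cube and have empty intersection, which is impossible. ∎

Let $(\theta,\theta')$ maximize $\langle\theta,B\theta'\rangle$ on $C\times C$, and write the maximum as $\cos\Delta$. Call a set *separated* if the distances between its distinct points have a positive lower bound.

**Lemma 5.3.** *If $\Delta<\pi$, then $M_\theta$ or $M_{\theta'}$ is separated.*

*Proof.* Suppose first that $\Delta=0$. If $x_1,x_2\in M_\theta$ and $\tau x_1=\tau x_2=\theta$, then (5.2) gives points $c\theta'$ arbitrarily close to both. Hence $x_1=x_2$. There are finitely many retractions, so $M_\theta$ is finite.

Now let $0<\Delta<\pi$, and suppose that neither set is separated. Choose segments $J,J'$ with endpoints in $M_\theta$ and $M_{\theta'}$, and with lengths as in Lemma 5.2. Since $G_0$ is finite, there are retractions with $\tau m_i=\theta$ and $\tau'm_i'=\theta'$ for $i=0,1$. Choose chambers $c_i'$ through $m_i'$ with $\tau'c_i'=\mathrm{id}$. Let $\varphi$ be as in (5.2).

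Approximate $\varphi$ by $\pi_c$, and $c\tau'$ by $g\in G$. This gives a net of elements $g$ with
$$\limsup\langle x,gx'\rangle\le\langle\varphi x,\tau'x'\rangle\le\cos\Delta\qquad(x,x'\in\partial).$$
Minimality of $\varphi$ forces $\pi_{gc_i'}\to\varphi$. Hence $\langle x,gm_i'\rangle\to\langle\varphi x,\theta'\rangle$, and this limit is $\cos\Delta$ for $x=m_0,m_1$.

We also have $\langle\varphi x,\tau'z'\rangle\le\langle\varphi x,\theta'\rangle$ for $x\in J$. This is trivial if $C$ is a point. If $C$ is an arc, then by Lemma 5.1 the function $\langle\varphi m_0,\cdot\rangle$ has derivative of size $\sin\Delta$ at its maximum $\theta'$. So $\theta'$ is an endpoint. For $x$ near $m_0$, it still maximizes $\langle\varphi x,\cdot\rangle$ on a fixed neighbourhood.

All these estimates are uniform on $J\times J'$. So $J$ and a suitable $gJ'$ contradict Lemma 5.2. ∎

### The case where $C$ is a point

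Here (5.1) and Lemma 5.3 force $\Delta=\pi$. The unique minimal set thus has diameter $\pi$. It contains an antipodal pair by Lemma 2.2(b), so it equals $\partial$ by Lemma 2.1(c). The action is minimal, and it is proximal because $u$ is constant.

### The case where $C$ is an arc

Here $\Delta<\pi$. By Lemma 5.3 and (5.1), $M=M_\xi$ is separated for an endpoint $\xi$ of $C$. Put $m=c_0\xi$ and $Q=M\cap S$. The set $Q$ is finite.

*We claim that $Q=\{\pm m\}$.* Take $\zeta\in C$ at a small distance $t>0$ from $\xi$. By (5.1) and Lemma 2.2(b), $M_\zeta$ contains infinitely many points of the circle of radius $t$ about $m$. Suppose a finite subset of $S$ has the same distance from all of them. Two distinct circles meet in at most two points, so $m$ or $-m$ belongs to this subset and realizes the distance.

Apply this to $-Q$, using that $\varrho_M$ is constant on $M_\zeta$. If $-m$ realizes the distance, then $Q=\{m\}$. This gives $\varrho_M(m)=0$, so $m$ is a fixed point, which is excluded. Hence $-m\in Q$. Then $\varrho_M=\pi$ on $M$, and $Q=-Q$.

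The minimum set of $\varrho_M$ is closed and invariant. It meets $S$ in the points farthest from $Q$. If $Q\ne\{\pm m\}$, this intersection is finite and contains neither $m$ nor $-m$. That contradicts the same observation, and the claim follows.

The closed invariant set $A=\{\varrho_M\le\pi/2\}$ meets $S$ in the equator $\Gamma$ of $\pm m$. Since $C/G_0$ is an interval with endpoint $\xi$, minimal sets are determined by their distance $t\in[0,\pi/2]$ from $M$. Denote them by $M(t)$. The set $M'=M(\pi/2)$ is the only minimal set in $A$. Every point of $Z$ lies on a segment of length $\pi/2$ from $M$ to $M'$.

*We claim that $\Gamma\subset M'$.* On $A$, the function $\varrho_{M'}$ is smallest on $M'$. Suppose its value there is less than $\pi$. Then every point of $M'\cap\Gamma$ maximizes the distance on $\Gamma$ to $-(M'\cap\Gamma)$, and this maximum is positive. So $M'\cap\Gamma$ is finite. By Lemma 2.2(b), every point of $M(t)\cap S$ lies on a meridian through this finite set. This contradicts (5.1).

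Thus $M'$ contains an antipodal pair. For $z\in\Gamma$ we have $M'\subset E(-z)\subset D(z)$. Lemma 2.1(b) now gives $z\in M'$, proving the claim.

Fix $0<t<\pi/2$. Each $z\in\Gamma$ is at distance $\pi/2-t$ from $M(t)\cap S$. So $M(t)$ meets the northern or the southern half of the meridian through $z$. These two alternatives define non-empty closed sets covering $\Gamma$, and therefore both hold for some $z$. Considering $-z$, we find an antipodal pair in $M(t)$. By Lemma 2.1(c), $Z=\partial$.

Finally, $\{\varrho_{M'}\le\pi/2\}$ is a union of minimal sets and meets $S$ in $\{\pm m\}$. So it equals $M$. Thus $M$ is both $\pi$-convex and separated, and its points are pairwise antipodal. Every point of $M'$ is at distance $\pi/2$ from every point of $M$. By (F3), $\partial$ is the join of $M$ and $M'$.

### Proof of parts 1–3

When there is no fixed point, we have proved part 3 and $Z=\partial$.

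Suppose that the action is geometric and has a fixed point at infinity. The centre of $G$ is finitely generated. It acts cocompactly on the set of points that a finite generating set of $G$ moves by at most a given amount. So every fixed point at infinity is a limit point of the centre.

The Flat Torus Theorem [BH, II.7.1] now gives an invariant convex subset $\mathbb R^j\times Y$, with $j\ge1$ and an invariant splitting, such that $G$ has no fixed point in $\partial Y$. Thus $\partial=S^{j-1}*\partial Y$, which proves part 3.

By the case already proved, each point of $\partial Y$ lies in a minimal set. It is therefore fixed by a minimal idempotent of $E$. This idempotent acts on $S^{j-1}$ as an isometry, hence trivially. So it fixes all segments from the given point to $S^{j-1}$, and again $Z=\partial$.

Lemma 2.1(c) gives the duality condition, completing part 1. By [Ba, Lemmas III.3.1–3.2], if $g_i^{\pm1}o$ converge to the ends of a rank one line, then $g_i$ has a rank one axis for large $i$. This proves part 2. ∎

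## 6. Minimal proximal actions have rank one

**Proposition 6.1.** *Let $X$ be geodesically complete, with $N\le2$. If $\partial$ is minimal and $C$ is a point, then $X$ contains a rank one line.*

Suppose not. Minimality implies the duality condition. By Ontaneda and Ricks [OR], there is then an integer $k$ such that the parallel sets of a dense set of lines are $k$-flats. In particular, every line lies in a $k$-flat. Here $2\le k\le N+1$.

We will use the following observation:
$$\sup_U\angle(\xi,\cdot)=\pi\quad\text{for every }\xi\in\partial\text{ and every non-empty open }U\subset\partial.\tag{6.1}$$
Indeed, finitely many translates $g_iU$ cover $\partial$. Choose $g$ taking all the points $g_i\xi$ close to the point $C$. A fixed antipode of that point lies in some $gg_iU$, and (6.1) follows by semicontinuity.

### Three lemmas about maximal flats

Call a direction $z$ *regular* for $F\in\Omega$ if the distance to $F$ tends to a limit at most $\kappa$ along every ray to $F[z]$.

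**Lemma 6.2.** *For each $F\in\Omega$, the regular directions are comeagre.*

*Proof.* Fix $y\in X$ and $a>\kappa$. The set of $z$ for which the ray $[y,F[z])$ stays at distance at least $a$ from $F$ is closed. Countably many pairs $(y,a)$ suffice, so we need only show that this set has empty interior.

Otherwise the rays from $y$ define a 1-Lipschitz map $\psi$ on an open convex cone in $\mathbb R^{N+1}$. It satisfies $d(\psi(p),F(p))\le d(y,F(0))$, and its image is at distance at least $a$ from $F$.

For fixed $w$, the non-negative defect $|w|-d(\psi(p+w),\psi(p))$ has sum at most $2d(y,F(0))$ along any progression with step $w$. So its average over large balls in the cone tends to zero. We can therefore recentre so that $\psi$ converges to an isometric embedding. Its image is parallel to the limit of $F$, at distance at least $a$. This is impossible. ∎

Suppose that $z$ is regular and that a flat $H$ contains a ray to $F[z]$. Recentring along this ray makes $H$ parallel to a subflat of $F$. Hence $H$ can be parametrized by an affine subspace of $\mathbb R^{N+1}$ so that
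$$\lim_{t\to\infty}d(H(p+tz),F(p+tz))\le\kappa\quad\text{for all }p.\tag{6.2}$$

In [S1], Stadler uses a periodic axis to exclude branching at small angles. We use instead a line whose parallel set is as large as possible.

For a closed set $P\subset X$ with base point $x$, take the largest cardinality of a $1/j$-separated subset of $P\cap\bar B(x,j)$. Divide it by a uniform upper bound, and sum over $j$ with weights $2^{-j}$. This *size* is strictly monotone and upper semicontinuous under pointed convergence.

Put $P(F,a)=P(F(\mathbb Ra))$, based at $F(0)$. Let $s(a)$ be its maximal size over $F\in\Omega$. The function $s$ is upper semicontinuous, so its continuity points are comeagre.

**Lemma 6.3.** *Let $z_0$ be a continuity point of $s$, and let $K>0$. For distinct directions $a,z$ sufficiently near $z_0$, the following holds. Let $F$ realize $s(a)$, and put $\Pi=F(\operatorname{span}(a,z))$. There is $\lambda$ such that, for every $r\in\mathbb R$ and every geodesic $\gamma:[-\lambda,\lambda]\to X$,*
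$$d(\gamma(t),F(ra+tz))\le K+1\ \text{ for all }t\quad\Longrightarrow\quad d(\gamma(0),P(\Pi))\le2.$$

*Proof.* First, for $a,z$ near $z_0$, every maximizer $F$ for $a$ satisfies
$$P(F,z)\cap\bar B(F(0),K+1)\subset\bar N_1(P(F,a)).\tag{6.3}$$
Otherwise, a recentred limit of the sets $P(F,a)$ would have size at least $s(z_0)$ and be properly contained in some $P(F',z_0)$.

Consider a line parallel to $F(\mathbb Rz)$ that meets this ball. It projects to a parallel line in $P(F,a)$, and the latter lies in $P(\Pi)$. So in (6.3) we may replace $P(F,a)$ by $P(\Pi)$.

If no $\lambda$ works, recentre counterexamples at $F(ra)$. The limit $F'$ is again a maximizer. The sets $P(F,a)$ converge to an isometric copy, which equals $P(F',a)$ by maximality. Hence the sets $P(\Pi)$ converge to the corresponding set $P(\Pi')$. The limit line contradicts the previous paragraph. ∎

Put $\kappa_2=\kappa+3$.

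**Lemma 6.4.** *For every $R_1$ there is $K$ with the following property. Let $F,a,z$ be as in Lemma 6.3, and put $\Pi_0=\operatorname{span}(a,z)$. There is $\varepsilon>0$ such that, for large $L$, every isometric embedding $H:\Pi_0\to X$ satisfying*

* (i) *$d(H(0),F(0))\le R_1$,*
* (ii) *$d(H(tz),F(tz))\le\varepsilon L$ for $|t|\le L$,*
* (iii) *for some $w,p$, we have $d(H(w+v),F(p+v))\le\kappa_2$ for all $v\in\Pi_0$ with $|v|\le L$,*

*also satisfies $d(H(ra),F(ra))<K$ for $|r|\le\varepsilon L$.*

*Proof.* Take $K>R_1$, and suppose the distance equals $K$ at some such $r$. By (ii) and convexity, Lemma 6.3 applies to the lines in direction $z$ through $H(0)$ and $H(ra)$, provided $\varepsilon$ is small. So both points are within $2$ of $P(\Pi)=\Pi_0\times Y$.

For $0\le t\le1$, let $(x_t,y_t)$ be the projection of $H(tra)$ to this product. Write $F(p+tra)=(x_*+tra,y_*)$. The two segments
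$$[H(tra),H(w+t'ra)]\quad\text{and}\quad[H(t'ra),H(w+tra)]$$
have the same midpoint. By (iii) and convexity, it follows that
$$|x_1-x_0-ra|\le6\kappa_2,\qquad|d(y_t,y_*)-d(y_{t'},y_*)|\le6\kappa_2.$$
Thus $d(\cdot,y_*)$ varies by at most $10\kappa_2$ on $[y_0,y_1]$.

This bounds $d(y_0,y_1)$ by a constant $K'$ depending only on $X$. Otherwise, recentring would produce a convex product $\mathbb R^2\times Y_\infty\subset X$ in which a Busemann function of $Y_\infty$ is constant on a line. That line would bound a flat half-plane in $Y_\infty$. By cocompactness, $X$ would contain a 4-flat.

Hence $K\le R_1+K'+6\kappa_2+4$. Any larger $K$ proves the lemma. ∎

We apply this lemma as follows. Recentre $F$ at points $F(-Lz)$ with $L\to\infty$, by elements $g_L$. Call the limit $F_\infty$, and put $\xi=F_\infty[z]$ and $\Pi_\infty=F_\infty(\Pi_0)$.

Let $y\in X$. Suppose there are planes $H_L$ that satisfy (i)–(iii) at scale $L/2$, with $H_L(-Lz)$ at bounded distance from $g_L^{-1}y$. We allow the origin of $F$ to be shifted by a bounded amount along $a$. By the lemma, $H_L$ and $F$ are at bounded distance on the triangle with vertices $-Lz$ and $\pm\frac12\varepsilon La$. So every limit of $g_LH_L$ has in its boundary a closed arc
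$$J\subset\partial\Pi_\infty\quad\text{centred at }\xi.$$
The radius $\iota>0$ of this arc does not depend on $y$.

### The case $k=N+1$

Take $R_1=\kappa+1$ and $a=z_0$. Let $F$ realize $s(a)$, and choose $z$ near $a$ and regular for $F$.

For $y\in X$, choose a $k$-flat containing the ray from $g_L^{-1}y$ to $F[z]$. Parametrize it as in (6.2), and let $H_L$ be its restriction to $\Pi_0$. Then $H_L(-Lz)$ is at bounded distance from $g_L^{-1}y$, and (ii) and (iii) hold.

Every limit of the lines $H_L(\mathbb Rz)$ is parallel to $F(\mathbb Rz)$. The asymptotic distance between two rays to $F[z]$ is a continuous function of their initial points. So by (6.2) the two lines have parametrized distance at most $\kappa$. This gives (i) for large $L$.

In the limit, every $y$ lies in a flat whose boundary contains $J$. Hence every element of $E$ is isometric on $J$. This is impossible, because $u$ is constant.

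### The case $k=N=2$

Fix a line $\ell_0$ whose parallel set is a 2-flat. By compactness, for every $R$ there is $T_R$ such that:

**(T)** Every 2-flat meeting both balls $B(\ell_0(\pm T_R),2)$ is $\frac18$-close to $P(\ell_0)$ on $B(\ell_0(0),R+1)$.

Call a line *$R$-thin* if some $G$-translate of it stays at distance less than $\frac18$ from $\ell_0$ on $[-T_R,T_R]$. By minimality, every ideal point has a translate near $\ell_0(-\infty)$. Extending the ray from $\ell_0(T_R)$ to this translate shows that every ideal point is the negative end of an $R$-thin line. Thinness persists if we perturb the negative end and keep the point at time $T_R$ fixed.

Fix $F_0\in\Omega$. Choose a continuity point $z$ of $s$ such that both $z$ and $-z$ are regular for $F_0$.

**Step 1.** *There is a plane $\Pi_0\ni z$ with the following property. For all $F\in\Omega$, $y\in X$ and $R>0$, there is an isometric embedding $H:\Pi_0\to X$ with $H(0)=y$ such that (iii) holds at scale $R$, and $H(tz)$ stays within $1$ of the ray $[y,F[z])$ for $0\le t\le R$.*

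Take an $R$-thin line $\ell$ with $\ell(-\infty)=F_0[-z]$, and put $b=\ell(T_R)$. By (T), any two 2-flats containing the ray $[b,F_0[-z])$ are $1$-close on the transverse segment of radius $R$ through $\ell(0)$. By convexity, they remain so along the whole half-strip towards $F_0[-z]$. By (6.2), they all follow a plane in $F_0$ with directions $z$ and $e_R\perp z$.

Choose a subsequence with $e_R\to e$ as $R\to\infty$, and put $\Pi_0=\operatorname{span}(z,e)$. For every $R$, some translate $F$ of $F_0$ now has the following property:

> There is $b\in X$ such that every 2-flat containing $[b,F[-z])$ has a parametrization $H:\Pi_0\to X$ in which this ray has direction $-z$ and $d(H(v),F(v))<\kappa_2$ for $|v|\le R$.

This condition is $G$-invariant, and it is open in $F$ by compactness. By minimality of $\Omega$, every flat in $\Omega$ has such a translate.

Given $F$ and $y$, recentre $F$ at $F(tz)$, $t\to\infty$, by elements $g_t$. Take $b$ for a suitable translate of the limit, and choose 2-flats containing the segments $[y,g_t^{-1}b]$. Seen from $y$, these segments converge to $[y,F[z])$. After applying $g_t$, they converge to the specified ray from $b$. For large $t$, the chosen flats have the required properties.

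**Step 2. A region of flat sectors.** A 1-thin line with negative end $F_0[z]$ comes within $\kappa+1$ of $F_0$. By openness, minimality and compactness of $\Omega$ modulo $G$, there is $R_1$ with the following property. For every $F\in\Omega$, some 1-thin line with negative end $F[z]$ passes within $R_1-3$ of $F(0)$.

Apply Lemmas 6.3 and 6.4 with this $R_1$, with $z_0=z$, and with $a\in\Pi_0$ close to $z$. Form $F_\infty$, $\xi$, $\Pi_\infty$ and $J$ as above. Let $h(y)$ be the limit of the distance to $\Pi_\infty$ along $[y,\xi)$. The function $h$ is 1-Lipschitz.

Suppose $h(y)<R_1-1$. For large $L$, the ray from $g_L^{-1}y$ to $F[z]$ enters the open $(R_1-1)$-neighbourhood of $\Pi$ after a bounded time. From then on it follows a line of $\Pi$ in direction $z$, which crosses $F(\mathbb Ra)$ at bounded distance from $F(0)$. Take this crossing point as origin. Step 1 supplies planes through $g_L^{-1}y$ satisfying (i)–(iii). We conclude:
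$$h(y)<R_1-1\quad\Longrightarrow\quad y\text{ lies in a 2-flat }H_y\text{ with }J\subset\partial H_y.\tag{6.4}$$
Every ray to $\xi$ in $H_y$ eventually enters the sector from $y$ over $J$. So $h$ is convex and bounded on $H_y$, hence constant there.

**Step 3. These flats reach an open subset of the boundary.** Choose a 1-thin line $\ell$ with $\ell(-\infty)=\xi$ and $h\le R_1-3$ on $\ell$. Put $x=\ell(0)$.

Consider the open set of points $y$ such that $[x,y]$ meets $B(\ell(T_1),\frac12)$ and
$$b_\xi(y)-b_\xi(x)-\tfrac14>\left(d(x,y)+\tfrac14\right)\cos\iota.\tag{6.5}$$
It contains $\ell(t)$ for large $t$. Let $\mathcal U$ be the component containing these points. By convexity, $\mathcal U$ contains a tail of the ray $[x,\eta)$ for every $\eta$ in some open neighbourhood $U$ of $\ell(+\infty)$.

Let $\mathcal S$ be the set of $y\in\mathcal U$ such that $h(y)\le R_1-2$ and some ray from $y$ to $J$ meets $\bar B(x,\frac12)$. This set is non-empty and closed in $\mathcal U$. We show that it is open.

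Let $y\in\mathcal S$, with $w\in\bar B(x,\frac12)$ on such a ray. The flat $H_y$ contains $[w,y]$ and $[w,\xi)$, so it passes within $1$ of both points $\ell(\pm T_1)$. By (T), it contains a point $w'$ within $\frac14$ of $x$. By (6.5), the ray in $H_y$ from $y$ through $w'$ ends at a point $\zeta\in J$.

For $y'$ near $y$, the ray $[y',\zeta)$ meets $B(x,\frac12)$. By (6.4), it lies in $H_{y'}$. Since $h$ is constant on this flat, $h(y')\le R_1-2$. Thus $y'\in\mathcal S$, and therefore $\mathcal S=\mathcal U$.

The function $b_\xi$ is affine on each $H_y$. So for $y\in\mathcal U$, it is within $\frac12$ of an affine function along $[x,y]$. Let $\rho_\eta$ be the ray from $x$ to $\eta\in U$. Passing to the limit gives
$$\left|b_\xi(\rho_\eta(t))-b_\xi(x)+t\langle\xi,\eta\rangle\right|\le1\qquad(t\ge0).$$
Hence $\langle\xi,\cdot\rangle$ is a uniform limit of continuous functions on $U$, so it is continuous there.

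Since $\ell$ lies in a 2-flat, $U$ contains a point that is not antipodal to $\xi$. On a neighbourhood of that point, $\angle(\xi,\cdot)$ is bounded away from $\pi$. This contradicts (6.1) and proves Proposition 6.1. ∎

### Proof of part 4

Suppose that $X$ is geodesically complete and has no rank one line. Then $N\ge1$. By Section 5 and Proposition 6.1, its Tits boundary is a join or a connected spherical building.

A join decomposition of the boundary of a geodesically complete CAT(0) space comes from a product decomposition [BH, II.9.24]. If the boundary is not a join, it is a thick irreducible building. By Leeb's theorem [Le, Main Theorem], a proper geodesically complete CAT(0) space with such a boundary is a Riemannian symmetric space or a Euclidean building. ∎
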